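\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PW}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The mixing exponent of the critical Ising model on sparse Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
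We prove that for every $d>1$, the continuous-time Glauber dynamics for the critical Ising model on $G(n,d/n)$ mixes in time $n^{1/2+o(1)}$ with high probability. The exponent is optimal, and the best previous upper bound was a polynomial of unspecified degree. Our upper bound holds for all external fields, and we also obtain matching bounds on both sides of the critical point. The proof tracks relative entropy while spins are pinned one at a time. Pinning only vertices of large degree makes the zero-field correlation bound sharp enough to give the right exponent.
\end{abstract}

\section{Introduction}
The Glauber dynamics for the Ising model resamples the spins of a graph one at a time. It is fast at high temperature and exponentially slow at low temperature. At the critical point its mixing time is predicted to be a power of the size of the system, and the value of this power is known in very few cases. We review the relevant results, always in continuous time, with each vertex updated at rate $1$. Time $t$ thus corresponds to about $nt$ updates.

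\medskip
\textbf{Complete Graph}: The critical mixing time is of order $\sqrt n$ \cite{LLP}. The passage from fast to slow mixing, through a window of width $n^{-1/2}$, is described in \cite{DLP1}.

\medskip
\textbf{Trees and Lattices}: At criticality, mixing is polynomial in the height on regular trees \cite{DLP2}, and polynomial in the side length on $\mathbb Z^2$ \cite{LS} and in dimensions at least five \cite{BD}. These arguments do not identify the exponent.

\medskip
\textbf{Bounded Degree Graphs}: The methods of Bauerschmidt and Dagallier \cite{BD} and of Chen and Eldan \cite{CE} give polynomial mixing at the tree threshold on all graphs of maximum degree $\Delta$, see \cite{CCYZ}. Following work of Bencs et al.\ \cite{Bencs}, Pei \cite{Pei} obtained the bound $O(n^{1+2/(\Delta-2)}\log n)$, as well as polynomial mixing up to distance $O(\sqrt{\log n/n})$ beyond the threshold.

\medskip
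\textbf{Sparse Random Graphs}: On $G(n,d/n)$ the critical point $\beta_c=\tanh^{-1}(1/d)$ is set by the average degree, so bounds in terms of the maximum degree do not apply. The mixing time is $n^{\Theta(1/\log\log n)}$ for fixed $0<\beta<\beta_c$ \cite{MS13} and exponential for fixed $\beta>\beta_c$ \cite{DM}. Prodromidis and Sly \cite{PS25} proved that at $\beta_c$ it is at most $n^D$, for an unspecified constant $D=D(d)$. In \cite{PS26} they proved a lower bound of order $\sqrt n$ in probability.

\medskip
We show that the exponent in their lower bound is the correct one.

\begin{thm}\label{main}
Let $d>1$, and let $\tmix$ be the mixing time of the Glauber dynamics for the Ising model on $G(n,d/n)$ with $d\tanh\beta=1$. For every $\eta>0$,
$$\lim_{n\to\infty}\PR\left(n^{1/2-\eta}\le\tmix\le n^{1/2+\eta}\right)=1.$$
\end{thm}

This is the case $\eps=0$ of a result that covers the whole near-critical range. Write
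$$\theta=\tanh\beta,\qquad \eps=d\theta-1,\qquad \eps_\pm=\max(\pm\eps,0),\qquad T_\eps=\min\{\sqrt n,\,1/\eps_-\}.$$

\begin{thm}\label{window}
Let $d>1$ and $a,\eta>0$. There are $c,C>0$ such that for every sequence $\beta=\beta_n\ge0$ with $\eps\le n^{-a}$, with high probability,
$$n^{-\eta}\,T_\eps\,e^{cn\eps_+^2}\ \le\ \tmix\ \le\ n^{\eta}\,T_\eps\,e^{Cn\eps_+^2}.$$
The upper bound holds simultaneously for all external fields.
\end{thm}

In particular, in this range mixing is polynomial if and only if $\eps_+=O(\sqrt{\log n/n})$. We do not prove the finer statement that $\tmix/\sqrt n$ is tight at $\beta_c$. We expect it to be true, but our argument loses factors of size $n^{o(1)}$.

As in \cite{PS25}, the upper bound comes from a deterministic theorem. For a directed edge $e$, let $e_-$ be its tail, $e_+$ its head and $\bar e$ its reversal. For a function $\psi$ on directed edges, put $\check\psi(e)=\psi(\bar e)$. The non-backtracking matrix is $B(e,f)=\one\{e_+=f_-,\ f\ne\bar e\}$. Let $\Sigma(u,v)$ be the expectation of $\sigma_u\sigma_v$ at zero field. Unlabelled norms are Euclidean or operator norms, so $\|\Sigma\|$ is a form of the susceptibility. The tree excess of a connected graph is $|E|-|V|+1$.

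\begin{thm}\label{determ}
For every $K\ge2$ there is $C=C(K)$ with the following property. Given $\eta\in(0,1/100)$ and $p,\delta_0\in(0,1)$, there are $\delta,C',n_0>0$ for which the following holds. Let $G$ be a graph on $n\ge n_0$ vertices. Let $\rho\in[1+1/K,K]$ and $\psi\ge0$ satisfy $B\psi=\rho\psi$ and $\langle\psi,\check\psi\rangle=1$, and set $\varphi(v)=\sum_{e_-=v}\psi(e)$. Assume that:
\begin{enumerate}
\item $\|\rho^{-m}B^m-\psi\check\psi^{\top}\|\le\rho^{-m/5}$ for all $m\ge\lfloor\delta\log n\rfloor$.
\item $\|\varphi\|_4^4\le K/n$ and $\|\varphi\|_\infty\le(\log n)^K/\sqrt n$.
\item There is a vertex set $W$ with $\sum_{v\in W}\varphi(v)^2\ge p$ such that
$$\sum_{e_-=v}\psi(e)^2\le\eta\,\varphi(v)^2\qquad\text{for every }v\in W.$$
\item For $0\le r\le\delta_0\log n$, every ball of radius $r$ has at most $K\rho^r\log n$ vertices and tree excess at most $1$, and the degrees along every self-avoiding path of length $r$ sum to at most $\eta\log n$.
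\item $\sum_{r\le L}\rho^{-r}c_r\le\log^2n$, where $L=\lceil50\log_\rho n\rceil$ and $c_r$ counts the cycles of length $r$ with a starting vertex and a direction.
\end{enumerate}
Let $\Lambda\in[\log^2n,n^{1-\eta}]$ and $\xi\in[0,n^{-\eta}]$. If $\|\Sigma\|\le\Lambda$ and $\theta\rho\le1+\xi$, then for every external field,
$$\tmix\le n^{C\eta}\,\Lambda\,e^{C'\xi\Lambda}.$$
\end{thm}

\begin{prop}\label{ER}
For every $d>1$ there is $K$ with the following property. For every $\eta\in(0,1/100)$ there are $p,\delta_0$ such that, for every $\delta>0$, the graph $G(n,d/n)$ satisfies the assumptions on $G$ in Theorem \ref{determ} with high probability, with $\rho$ the spectral radius of $B$.
\end{prop}

\subsection{Outline of the paper}
Section 2 collects the tools we need. In Section 3 we prove Theorem \ref{determ}, in three steps.
\begin{itemize}
\item We pin random vertices of $W$ one at a time. By entropic independence \cite{AJKPV} and the inequality of Ding, Song and Sun \cite{DSS}, each pin removes at most a fraction $\lambda/|W|$ of the remaining relative entropy. Here $\lambda$ is the norm, on $W$, of the zero-field correlation matrix of the unpinned graph. Accumulating such losses along a sequence of pinnings is the scheme of \cite{CLV,CE,CCYZ}.
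\item If $\lambda/|W|\le\kappa/j$ after $j$ pins, the total loss is about $\Lambda^\kappa$, so everything depends on the constant $\kappa$. A vertex $v$ contributes to $\lambda$ in proportion to $\varphi(v)^2$. Pinning it blocks non-backtracking walks in proportion to $\varphi(v)^2-\sum_{e_-=v}\psi(e)^2$. By Condition 3 the two agree up to a factor $1-\eta$, which gives $\kappa=1+O(\eta)$. This choice of the vertices to pin is the main new idea. In $G(n,d/n)$ we take vertices of large constant degree whose branches grow at comparable rates, so the high degrees that were the obstacle in \cite{PS25} now work in our favor.
\item After about $n/\log n$ pins the remaining system mixes in time $n^{O(\eta)}$, by an $\ell^2$ version of the recursion of Mossel and Sly \cite{MS13}. Censoring \cite{PW} transfers the result to the Glauber dynamics. Censoring and entropic independence were combined earlier by Feng and Yang \cite{FY}.
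\end{itemize}
Section 4 proves Proposition \ref{ER} and estimates $\rho$ and $\|\Sigma\|$. The idea of controlling long walks by the rank-one approximation of \cite{BLM} is taken from \cite{PS25}. Section 5 completes the proof of Theorem \ref{window}.

\section{Preliminaries}
\subsection{Ising Model and Glauber Dynamics}
\begin{defn}
The Ising model on a graph $F=(V,E)$ at inverse temperature $\beta\ge0$ with field $h\in\R^V$ is the measure
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big),\qquad\sigma\in\{-1,1\}^V.$$
The field is zero unless one is mentioned. In the Glauber dynamics, each spin is resampled at rate $1$ from its conditional law given the others. The mixing time $\tmix$ is the first time at which the chain is within $1/4$ of $\mu$ in total variation from every initial state. The relaxation time is
$$\trel=\sup_f\frac{\Var_\mu f}{\sum_v\E_\mu\Var_\mu(f\mid\sigma_{V\setminus\{v\}})}.$$
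\end{defn}
We use the following standard facts \cite{LP}. We have $\tmix\ge\trel\log2$. At time $k\tmix$ the distance to $\mu$ is at most $2^{-k}$. If the initial law satisfies $\nu\le e^b\mu$, the distance at time $t$ is at most $e^{b/2-t/\trel}$. Finally, if $X^+,X^-$ are the monotonically coupled chains started from all plus and all minus, the distance at time $t$ from any initial state is at most $\sum_v\PR(X_t^+(v)\neq X_t^-(v))$.

\begin{thm}[Censoring, \cite{PW}]\label{censor}
Suppose that updates of $X^+$ are suppressed according to a schedule that is independent of the dynamics. At each time, the resulting chain stochastically dominates $X^+$. The reverse domination holds for $X^-$.
\end{thm}

\begin{prop}[Proposition 4 of \cite{MS09}]\label{local}
Let $F$ have tree excess $s$ and a rooted spanning tree in which the degrees along each path from the root sum to at most $m$. Then $\trel\le e^{4\beta(m+s)}$ for all boundary conditions and external fields.
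\end{prop}

The next lemma lets us avoid any assumption on the size of the field.

\begin{lem}\label{burn}
For any field and initial state, the law of the dynamics at time $t>0$ is within $|V|e^{-t}$ in total variation of a probability measure $\nu\le e^{6\beta|E|}\mu$.
\end{lem}
\begin{proof}
Let $\nu$ be the law conditioned on every vertex having been updated, and let $\pi_v(s)=e^{sh_v}/(2\cosh h_v)$. Whatever the past, the last update at $v$ produces $s$ with probability at most $e^{2\beta\deg v}\pi_v(s)$. Hence $\nu\le e^{4\beta|E|}\prod_v\pi_v\le e^{6\beta|E|}\mu$.
\end{proof}

\subsection{Correlations and Entropy}
Let $\Sigma_F$ be the zero-field correlation matrix of $F$. Let $A_m^F(u,v)$ be the number of non-backtracking walks of length $m$ from $u$ to $v$ in $F$. We omit $F$ when $F=G$. By Griffiths' inequalities, $\Sigma_F$ is nonnegative and increases entrywise with $\beta$ and with $F$. By Fisher's bound \cite{Fisher},
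\begin{equation}\label{fisher}
\Sigma_F(u,v)\le\sum_{\omega:u\to v\text{ self-avoiding}}\theta^{|\omega|}\le\one_{u=v}+\sum_{m\ge1}\theta^mA_m^F(u,v).
\end{equation}

\begin{thm}[Corollary 1.3 of \cite{DSS}]\label{dss}
For every external field, $\Cov_\mu(\sigma_u,\sigma_v)\le\Sigma_F(u,v)$.
\end{thm}

Define the influence
$$I(u,v)=\tfrac12\big(\E_\mu[\sigma_v\mid\sigma_u=1]-\E_\mu[\sigma_v\mid\sigma_u=-1]\big)=\frac{\Cov_\mu(\sigma_u,\sigma_v)}{\Var_\mu\sigma_u}.$$
It does not depend on $h_u$, so we may choose $h_u$ to make $\Var_\mu\sigma_u=1$. Theorem \ref{dss} and the FKG inequality then give, for every field,
\begin{equation}\label{infl}
0\le I(u,v)\le\Sigma_F(u,v).
\end{equation}

\begin{lem}\label{boundary}
Suppose that the ball $\ball_F(v,R)$ has tree excess at most $1$. Let $f(\tau)$ be the mean of $\sigma_v$ given that the spins at distance $R$ from $v$ equal $\tau$. For every field and all $\tau\ge\tau'$,
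$$\tfrac12\big(f(\tau)-f(\tau')\big)\le\sum_w2\theta^RA_R^F(v,w)\,\one\{\tau_w\ne\tau'_w\}.$$
\end{lem}
\begin{proof}
Change the boundary spins one at a time. When all of them except $w$ are fixed, we have an Ising model with fields on $\ball_F(v,R-1)\cup\{w\}$. This graph has at most two self-avoiding paths from $v$ to $w$, each of length at least $R$. Apply \eqref{infl} and \eqref{fisher}, and note that $A_R^F(v,w)\ge1$.
\end{proof}

Write $H(\nu|\mu)$ for relative entropy, and $\nu_S$ for the marginal of $\nu$ on $S$. The following is a case of the entropic independence criterion of \cite{AJKPV}. We include a proof because the exact constant matters.

\begin{lem}\label{EI}
Let $U\subseteq V$, and let $\lambda$ be the norm of the restriction of $\Sigma_F$ to $U\times U$. For every field and every probability measure $\nu$,
$$\sum_{v\in U}H(\nu_v|\mu_v)\le\lambda H(\nu|\mu).$$
\end{lem}
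\begin{proof}
Let $\Phi(x)=\log\E_\mu e^{\langle x,\sigma_U\rangle}$. Then $x\mapsto m=\nabla\Phi(x)$ is a diffeomorphism from $\R^U$ onto $(-1,1)^U$. The Hessian of $\Phi$ is the covariance of $\sigma_U$ in an Ising model with a different field. Its correlation coefficients are $\sqrt{I(u,v)I(v,u)}\in[0,\Sigma_F(u,v)]$. Hence $\nabla^2\Phi\preceq\lambda\operatorname{diag}(1-m_v^2)$, and the Legendre transform satisfies
$$\lambda\nabla^2\Phi^*(m)\succeq\operatorname{diag}\big((1-m_v^2)^{-1}\big)=\nabla^2\Psi(m).$$
Here $\Psi(m)$ is the sum over $v\in U$ of the entropy, relative to $\mu_v$, of a spin with mean $m_v$. Both $\Phi^*$ and $\Psi$ vanish together with their gradients at $\E_\mu\sigma_U$, so $\Psi\le\lambda\Phi^*$. The Gibbs variational principle gives $\Phi^*(\E_\nu\sigma_U)\le H(\nu|\mu)$. This proves the lemma when $\nu$ has full support, and the general case follows by continuity.
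\end{proof}

\section{Proof of Theorem \ref{determ}}
In this section $C$ denotes constants that depend only on $K$, and $C'$ denotes constants that depend on $K,\eta,p,\delta_0$. They may change from line to line, and $n$ is always large. Note that $\beta\le C$.

After decreasing $\delta_0$ we may assume that $\delta_0\le\eta/(2\log K)$, so that the balls in Condition 4 have at most $n^\eta$ vertices. Fix a positive integer $k_*$ with $\sqrt K\,(1-\frac{\eta p}{4K})^{k_*}\le\frac15$, and set
$$\delta=\frac{\delta_0}{2k_*+2},\qquad\ell=\lfloor\delta\log n\rfloor,\qquad R=(2k_*+1)\ell+1\le\delta_0\log n,\qquad L'=\lceil L/\eta\rceil.$$

\subsection{Reduction to a Block Dynamics}
Let $N=|W|$. Let $v_1,v_2,\dots$ be independent uniform elements of $W$, and put
$$S_j=\{v_1,\dots,v_j\},\qquad J=\lfloor\eta N/\ell\rfloor.$$
One step of the \emph{block dynamics} draws a fresh copy of $S_J$ and resamples all spins outside it from their conditional law. Call a set $S$ \emph{good} if $\|2\theta^RA_R^{G-S}\|\le\frac12$.

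\begin{lem}\label{pinned}
If $S$ is good, the Glauber dynamics on $G-S$ has mixing time at most $n^{C\eta}$ for every field.
\end{lem}

\begin{lem}\label{block}
For suitable $C,C'$, put $\gamma=n^{-C\eta}\Lambda^{-1}e^{-C'\xi\Lambda}$. Then $S_J$ is good with probability at least $1-\gamma n^{-5}$. Moreover, for every field and every $\nu$,
$$\E\,H(\nu_{S_J}|\mu_{S_J})\le(1-\gamma)H(\nu|\mu).$$
\end{lem}

We first deduce the theorem from these two lemmas.

\begin{proof}[Proof of Theorem \ref{determ}]
Resampling the spins outside $S$ turns $\nu$ into a measure whose entropy relative to $\mu$ is $H(\nu_S|\mu_S)$. By convexity and Lemma \ref{block}, each step of the block dynamics multiplies the relative entropy by at most $1-\gamma$.

Consider the following censored dynamics. Run without censoring for time $5\log n$. Then perform $Q=\lceil10\gamma^{-1}\log n\rceil$ rounds, each of duration $n^{C\eta}\lceil\log_2(n^5/\gamma)\rceil$. In each round, draw a fresh copy of $S_J$ and suppress the updates in it.

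By Lemma \ref{burn}, the law before the first round is within $n^{-4}$ of a measure $\nu$ with $H(\nu|\mu)\le6\beta|E|\le n^2$. By Lemmas \ref{pinned} and \ref{block}, each round is within $2\gamma n^{-5}$ in total variation of a step of the block dynamics. After $Q$ such steps the relative entropy of $\nu$ is at most $n^{-8}$. By Pinsker's inequality, the censored chain is therefore within $3n^{-4}$ of $\mu$ at its final time $t$, from any initial state.

Theorem \ref{censor} now gives $\E X_t^+(v)\le\E_\mu\sigma_v+6n^{-4}$ and $\E X_t^-(v)\ge\E_\mu\sigma_v-6n^{-4}$. Thus $\sum_v\PR(X_t^+(v)\ne X_t^-(v))\le6n^{-3}$, and $\tmix\le t\le n^{C\eta}\Lambda e^{C'\xi\Lambda}$.
\end{proof}

\subsection{Mixing after Pinning}
\begin{proof}[Proof of Lemma \ref{pinned}]
Let $F=G-S$ and $\Gamma=2\theta^RA_R^F$. Fix a vertex $v$ of $F$ and let $U=\ball_F(v,R-1)$. This ball has at most $n^\eta$ vertices and at most $n^\eta$ edges. Condition 4 and Proposition \ref{local}, applied with a breadth-first tree, bound the relaxation time in $U$ by $n^{C\eta}$. Together with Lemma \ref{burn}, this gives a time $T\le n^{C\eta}$ at which the dynamics in $U$ is within $n^{-5}$ of equilibrium, for every $v$, field, boundary condition and initial state.

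For the dynamics on $F$, let
$$u_s(v)=\PR(X_s^+(v)\ne X_s^-(v))=\tfrac12\big(\E X_s^+(v)-\E X_s^-(v)\big).$$
Suppress the updates outside $U$ during $[s,s+T]$. By Theorem \ref{censor}, this can only increase the right side at time $s+T$. Given the configurations at time $s$, the means of the two censored spins at $v$ at time $s+T$ are within $2n^{-5}$ of $f(X_s^+)$ and $f(X_s^-)$, where $f$ is as in Lemma \ref{boundary}. That lemma gives
$$u_{s+T}\le\Gamma u_s+2n^{-5}\one$$
coordinatewise. Since $\|\Gamma\|\le\frac12$, we get $\|u_{kT}\|\le2^{-k}\sqrt n+4n^{-4}$. For $k=\lceil3\log_2n\rceil$ this implies $\sum_vu_{kT}(v)=o(1)$.
\end{proof}

\subsection{The Perron Walk}
Let $P_\pm(v,e)=\one\{e_\pm=v\}$. Then $A_m=P_-B^{m-1}P_+^\top$ and $\varphi=P_-\psi=P_+\check\psi$. The eigenvalue equation reads
\begin{equation}\label{eig}
\varphi(e_+)=\rho\psi(e)+\psi(\bar e),
\end{equation}
and by reversal $B^\top\check\psi=\rho\check\psi$. Condition 4 bounds all degrees, and hence $\|P_\pm\|^2$, by $\log n$. Conditions 2 and 3 and the Cauchy--Schwarz inequality give $\|\psi\|^2\le\|\varphi\|^2\le\sqrt K$ and $N\ge p^2n/K$. By Condition 1,
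\begin{equation}\label{rankone}
\|\rho^{1-m}A_m-\varphi\varphi^\top\|\le\rho^{-(m-1)/5}\log n\qquad(m>\ell).
\end{equation}
In a graph of tree excess at most $1$, two vertices are joined by at most two non-backtracking walks of any given length. For $m\le\ell$ we bound the norm of the symmetric matrix $A_m$ by its largest row sum, and for $m>\ell$ we use \eqref{rankone}. This gives
\begin{equation}\label{Am}
\|A_m\|\le C\rho^m\log n\quad(m\le\ell),\qquad\|A_m\|\le C\rho^m\quad(m>\ell).
\end{equation}

\begin{defn}
The Perron walk is the random non-backtracking walk with law
$$\PW(e_1,\dots,e_m)=\rho^{1-m}\check\psi(e_1)\psi(e_m).$$
We denote its vertices by $x_0,x_1,\dots$, so that $x_i$ is the head of $e_i$.
\end{defn}
The eigenvalue equations show that these laws are consistent and stationary. By \eqref{eig},
$$\PW(x_i=v)=\sum_{e_+=v}\psi(\bar e)\psi(e)=\frac1\rho\Big(\varphi(v)^2-\sum_{e_-=v}\psi(e)^2\Big).$$
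Write $\varphi_W$ for the restriction of $\varphi$ to $W$. Condition 3 yields the key inequality
\begin{equation}\label{key}
\pi_W:=\PW(x_i\in W)\ge\frac{1-\eta}{\rho}\,\|\varphi_W\|^2\ge\frac p{2K}.
\end{equation}

\begin{lem}\label{selfint}
For every $m$, the probability that $x_0,\dots,x_m$ are not distinct is at most
$$\frac{Km^2}n+\frac{m(\log n)^{2K+3}}n.$$
\end{lem}
\begin{proof}
If they are not distinct, then some $x_i,\dots,x_{i+r}$ traverse a cycle. Fix $i$. By Conditions 2 and 5, the probability that this happens for some $r\le L$ is at most $\|\varphi\|_\infty^2\sum_{r\le L}\rho^{1-r}c_r\le(\log n)^{2K+3}/n$. For $r>L$, we use $\psi(e)\le\varphi(e_+)$ and \eqref{rankone} to get
$$\PW(x_i=x_{i+r})\le\sum_v\varphi(v)^2\rho^{1-r}A_r(v,v)\le\sum_v\varphi(v)^2\big(\varphi(v)^2+n^{-9}\big)\le\frac{2K}n.$$
There are at most $m^2/2$ pairs $(i,r)$ of the second kind.
\end{proof}

Let $\hat B=B/\rho$ and $\hat B_S(e,f)=\hat B(e,f)\one\{e_+\notin S\}$. The probability of avoiding $S$ is
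$$q_m(S):=\PW(x_1,\dots,x_m\notin S)=\langle\check\psi,\hat B_S^m\psi\rangle.$$

\begin{lem}\label{hit}
Let $m\in\{\ell,L'\}$ and $1\le j\le\eta N/m$. With probability at least $1-\exp(-j/(\log n)^{4K+1})$,
$$q_m(S_j)\le1-(1-2\eta)\,\pi_W\,mj/N.$$
\end{lem}
\begin{proof}
Let $Y\le m$ be the number of distinct vertices of $W$ among $x_1,\dots,x_m$. By Lemma \ref{selfint}, its mean is at least $m(\pi_W-o(1))$. Given the walk, $S_j$ meets it with probability
$$1-(1-Y/N)^j\ge(1-\eta/2)\,jY/N.$$
Hence $\E\,q_m(S_j)\le1-(1-\eta)\pi_Wmj/N$. Changing one of $v_1,\dots,v_j$ changes $q_m(S_j)$ by at most $m\|\varphi\|_\infty^2\le m(\log n)^{2K}/n$. By McDiarmid's inequality, an upward deviation of $\eta\pi_Wmj/N$ has probability at most $\exp(-2\eta^2\pi_W^2j/(\log n)^{4K})$.
\end{proof}

\subsection{Analysis of the Block Dynamics}
Let $\lambda(S)$ be the norm of $\Sigma_{G-S}$ restricted to $W\setminus S$. It decreases with $S$ and is at most $\Lambda$. Put
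$$j_0=\Big\lceil N\Big(\frac1\Lambda+\frac{\xi}{\eta\pi_W}\Big)\Big\rceil,\qquad j_1=\lfloor\eta N/L'\rfloor,$$
so that $j_0\le j_1\le J$. Let $\mathcal G$ be the event that the bound of Lemma \ref{hit} holds for $m=L'$ and all $j_0\le j\le j_1$, and also for $m=\ell$ and $j=J$. Since $j_0\ge(n^\eta+\xi n)/C'$,
\begin{equation}\label{alpha}
\alpha:=\PR(\mathcal G^c)\le\exp\big(-n^{\eta/2}-\xi n^{1-\eta/2}\big).
\end{equation}

\begin{lem}\label{sharp}
On $\mathcal G$, the set $S_J$ is good, and for $j_0\le j\le j_1$,
$$\lambda(S_j)\le(1+C\eta)\frac Nj+C\ell\log n+CL.$$
\end{lem}
\begin{proof}
Inequalities between matrices in this proof are entrywise. On $V\setminus S$ we have
\begin{equation}\label{killed}
\theta^mA_m^{G-S}\le\theta(1+\xi)^{m-1}P_-\hat B_S^{m-1}P_+^\top.
\end{equation}

First take $S=S_J$. On $\mathcal G$ we have $q_\ell(S)\le1-\eta\pi_W/2\le1-\frac{\eta p}{4K}$. We ignore the pinned set in every other block of $\ell$ steps and apply Condition 1:
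$$\hat B_S^{R-1}\le(\hat B^\ell\hat B_S^\ell)^{k_*}\hat B^\ell=q_\ell(S)^{k_*}\psi\check\psi^\top+\mathcal E,\qquad\|\mathcal E\|\le C'\rho^{-\ell/5}.$$
By \eqref{killed} and the choice of $k_*$, we get $\|\theta^RA_R^{G-S}\|\le\frac15+o(1)$. So $S_J$ is good.

Now take $S=S_j$ with $j_0\le j\le j_1$, and bound $\Sigma_{G-S}$ by \eqref{fisher}. By \eqref{Am}, the identity and the terms with $m\le L$ have total norm at most $C\ell\log n+CL$.

For the other terms, put $\psi'=\psi+n^{-5}\one$ and $\varphi'=P_-\psi'$. Condition 1 shows that $\hat B^m\le\psi'(\check\psi')^\top$ for all $m\ge L$. Let $y=\pi_WL'j/N$. The range of $j$ ensures that $y\le\eta$, that $\xi L'\le\eta y$ and that $n^{-4}\le\eta y$. Since $\|\hat B_S^{L'}\|\le\|\hat B^{L'}\|\le C$, on $\mathcal G$ we have
$$q':=\langle\check\psi',\hat B_S^{L'}\psi'\rangle\le q_{L'}(S)+n^{-4}\le1-(1-3\eta)y,$$
and therefore $(1+\xi)^{L+L'}q'\le e^{-(1-5\eta)y}$.

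For $m>L$, write $m-1=i(L+L')+L+r$ with $i\ge0$ and $0\le r<L+L'$. Ignoring the pinned set outside the $i$ blocks of length $L'$ gives
$$\hat B_S^{m-1}\le(\hat B^L\hat B_S^{L'})^i\hat B^{L+r}\le(q')^i\,\psi'(\check\psi')^\top.$$
We insert this in \eqref{killed} and sum over $i$ and $r$. On $W\setminus S$, the terms with $m>L$ have total norm at most
$$(1+o(1))\,\theta\|\varphi'_W\|^2\,\frac{L+L'}{1-e^{-(1-5\eta)y}}\le(1+C\eta)\,\frac{\theta\|\varphi_W\|^2}{\pi_W}\cdot\frac Nj.$$
By \eqref{key}, $\theta\|\varphi_W\|^2/\pi_W\le(1+\xi)/(1-\eta)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
Let $D(S)=H(\nu|\mu)-H(\nu_S|\mu_S)$. By the chain rule, this is the average over $\sigma_S\sim\nu_S$ of the relative entropy of $\nu(\cdot\mid\sigma_S)$ with respect to $\mu(\cdot\mid\sigma_S)$. In particular $0\le D(S)\le D(\emptyset)=H(\nu|\mu)$. The measure $\mu(\cdot\mid\sigma_S)$ is an Ising model with fields on $G-S$. Applying Lemma \ref{EI} to it and averaging over $\sigma_S$, we obtain
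$$\sum_{v\in W}\big(D(S)-D(S\cup\{v\})\big)\le\lambda(S)D(S).$$
Set $\lambda_j=\Lambda$ for $j<j_0$, and
$$\lambda_j=(1+C\eta)\frac N{\min(j,j_1)}+C\ell\log n+CL\qquad\text{for }j\ge j_0.$$
By Lemma \ref{sharp} and monotonicity, $\lambda(S_j)\le\lambda_j$ except with probability $\alpha$. Hence
$$\E D(S_{j+1})\ge(1-\lambda_j/N)\,\E D(S_j)-\alpha D(\emptyset).$$
All the ratios $\lambda_j/N$ are $o(1)$, so iterating gives
\begin{equation}\label{iterate}
\E D(S_J)\ge\Big[\exp\Big(-(1+\eta)\sum_{j<J}\frac{\lambda_j}N\Big)-J\alpha\Big]D(\emptyset).
\end{equation}
The terms with $j<j_0$ sum to at most $2+C'\xi\Lambda$. Since $N/j_0\le\Lambda$ and $J/j_1\le C'$, the remaining terms sum to at most
$$(1+C\eta)\Big(1+\log\frac N{j_0}+\frac J{j_1}\Big)+\frac\eta\ell\,(C\ell\log n+CL)\le\log\Lambda+C\eta\log n+C'.$$
Thus the exponential in \eqref{iterate} is at least $2\gamma$ for suitable $C,C'$. By \eqref{alpha} and $\Lambda\le n^{1-\eta}$, we have $\alpha\le\gamma n^{-5}$. This gives $\E D(S_J)\ge\gamma D(\emptyset)$, and Lemma \ref{sharp} gives the statement about goodness.
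\end{proof}

\section{Structural Results for $G(n,d/n)$}
From now on $G=G(n,d/n)$. In this section the constants $c,C$ depend only on $d$ unless we say otherwise. Let $\ell_0=\lfloor\frac1{20}\log_dn\rfloor$.

\subsection{Neighborhood Structure}
With high probability, for all $v$ and all $r\le\frac1{10}\log_dn$,
\begin{equation}\label{balls}
|\ball(v,r)|\le Cd^r\log n\quad\text{and}\quad\ball(v,r)\text{ has tree excess at most }1.
\end{equation}
See \cite{MS09}, or the events $A_n^{(1)}$ and $A_n^{(2)}$ in Section 4 of \cite{PS25}. It follows that the row and column sums of $B^r$ are at most $Cd^r\log n$ for these $r$.

\begin{lem}\label{degsum}
For every $\eta>0$ there is $\delta_0>0$ such that, with high probability, the degrees along every self-avoiding path of length at most $\delta_0\log n$ sum to at most $\eta\log n$.
\end{lem}
\begin{proof}
Given that a path of length $r$ is present, its degree sum is stochastically dominated by $2r+2Y$, where $Y\sim\mathrm{Bin}((r+1)n,d/n)$. Take $\delta_0\le\eta/4$ and $s=12/\eta$. Then
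$$\PR\big(Y\ge\tfrac\eta4\log n\big)\le n^{-3}\exp\big((r+1)de^s\big).$$
The expected number of paths of length $r$ is at most $nd^r$. For small $\delta_0$, the expected number of violating paths tends to $0$.
\end{proof}

Let $g=d^{-\ell_0}B^{\ell_0}\one$, which measures the growth of the branch behind each directed edge.

\begin{lem}\label{lln}
There are constants $b_1,C$ and $p_k>0$ such that for each fixed $k\ge1$, with high probability:
\begin{enumerate}
\item $\|P_-g\|_4^4\le Cn$.
\item At least $p_kn$ vertices have degree $k$ and satisfy $\frac12\le g(e)\le b_1$ on all their outgoing edges.
\end{enumerate}
\end{lem}
\begin{proof}
The values of $g$ on the edges leaving $v$ are determined by $\ball(v,\ell_0+1)$. This ball has expected size $O(n^{1/20})$. Explore the balls around two given vertices, stopping if $n^{1/10}$ vertices are found. This couples them with two independent Poisson$(d)$ Galton--Watson trees, with failure probability $O(n^{-1/20})$. Now consider any function of the ball that is bounded by a power of $\log n$. By Chebyshev's inequality, its average over $v$ differs from its mean on the tree by $o(1)$ in probability.

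On the tree, given the degree of the root, the values $g(e)$ are independent copies of the normalized generation size $Z$. This variable has mean $1$, and each of its moments is bounded uniformly in $\ell_0$. For the first claim, use the function $\min\{(P_-g)(v)^4,\log^5n\}$; the truncation has no effect under \eqref{balls}. For the second, the Paley--Zygmund and Markov inequalities give $\PR(\frac12\le Z\le b_1)\ge1/b_1$ for a large constant $b_1$. Then use the indicator of the event in question.
\end{proof}

\subsection{Non-Backtracking Walks in $G(n,d/n)$}
We use the following result of Bordenave, Lelarge and Massouli\'e, in the form recorded in Section 4.2 of \cite{PS25}.

\begin{prop}[\cite{BLM}]\label{blm}
Let $\ell\sim\kappa\log_dn$ with $0<\kappa<1/6$, and let $\phi=B^\ell\one/\|B^\ell\one\|$. There are constants $c_0,c_1>0$ such that with high probability
$$\|B^\ell-\vartheta\,\zeta\check\phi^\top\|\le(\log n)^{c_1}d^{\ell/2},$$
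for some unit vector $\zeta$ with $\langle\zeta,\check\phi\rangle\ge c_0$ and some $\vartheta\in[c_0d^\ell,c_1d^\ell]$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{ER}]
All statements in this proof hold with high probability.

\emph{Condition 1.} Let $\ell\le\ell_0$ be as in Proposition \ref{blm}. Put
$$T=B^\ell/\vartheta,\qquad T_0=\zeta\check\phi^\top,\qquad t_0=\langle\zeta,\check\phi\rangle\in[c_0,1],\qquad\epsilon_n=(\log n)^{c_1}d^{-\ell/2}.$$
The resolvent $(z-T_0)^{-1}=z^{-1}I+T_0/(z(z-t_0))$ is bounded on the circle $|z-t_0|=c_0/2$, and $\|T-T_0\|=O(\epsilon_n)$. So the Riesz projection $\Pi$ of $T$ for this circle has rank one, and
$$\|\Pi-T_0/t_0\|=O(\epsilon_n),\qquad\|T(I-\Pi)\|=O(\epsilon_n).$$
Thus $T$ has one simple eigenvalue inside the circle, and all its other eigenvalues are $O(\epsilon_n)$. By the Perron--Frobenius theorem, this eigenvalue is $\rho^\ell/\vartheta$, where $\rho$ is the spectral radius of $B$, and it has an eigenvector $\psi\ge0$ with $B\psi=\rho\psi$. The left eigenvector is $\check\psi$. After normalizing so that $\langle\psi,\check\psi\rangle=1$, we have $\Pi=\psi\check\psi^\top$. Consequently,
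\begin{equation}\label{perron}
\rho^\ell\asymp d^\ell,\qquad1\le\|\psi\|^2=\|\Pi\|=O(1),\qquad\big\|\psi/\|\psi\|-\phi\big\|=O(\epsilon_n),
\end{equation}
where the last bound follows by applying $\Pi^\top$ to $\zeta$. If $m=i\ell+r$ with $i\ge1$ and $0\le r<\ell$, then
$$\|\rho^{-m}B^m-\Pi\|\le\|\rho^{-\ell}B^\ell(I-\Pi)\|^i\,\|\rho^{-r}B^r\|\le O(\epsilon_n)^i\cdot O(\log n)\le\rho^{-2i\ell/5}\le\rho^{-m/5}.$$
Taking $\ell=\min(\lfloor\delta\log n\rfloor,\ell_0)$ gives Condition 1. Neither $\rho$ nor $\psi$ depends on $\ell$. From here on we use \eqref{perron} with $\ell=\ell_0$, so that no constant depends on $\delta$.

\emph{Conditions 4 and 5.} By \eqref{perron}, $\rho\to d$, and $\rho^r\asymp d^r$ uniformly in $r\le60\log_dn$. Condition 4 then follows from \eqref{balls} and Lemma \ref{degsum}. Condition 5 follows from $\E c_r\le d^r$ and Markov's inequality.

\emph{Condition 3.} Lemma \ref{lln} with $k=1$ gives $\|g\|^2\asymp n$. By \eqref{perron},
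$$\sqrt n\,\psi=bg+w,\qquad c\le b\le C,\qquad\|w\|\le n^{1/2-1/50}.$$
Only $o(n)$ edges have $|w(e)|>b/4$. So for each $k$, at least $p_kn/2$ vertices of degree $k$ satisfy
$$b/4\le\sqrt n\,\psi(e)\le2bb_1$$
on all outgoing edges. Call this set $W_k$. For $v\in W_k$ we have $\varphi(v)\ge kb/(4\sqrt n)$, and hence
$$\sum_{e_-=v}\psi(e)^2\le\frac{2bb_1}{\sqrt n}\,\varphi(v)\le\frac{8b_1}k\,\varphi(v)^2.$$
Condition 3 holds with $W=W_k$, where $k=\lceil8b_1/\eta\rceil$.

\emph{Condition 2.} The set $W_1$ shows that $\|\psi\|_1\ge c\sqrt n$. Let $m$ be the least multiple of $\ell_0$ with $m\ge L$, so that $m/\ell_0\le C$. By Condition 1 and the bound on the row sums of $B^{\ell_0}$,
$$\|\psi\|_1\|\psi\|_\infty=\|\Pi\one\|_\infty\le\|\rho^{-m}B^m\one\|_\infty+1\le(\log n)^C.$$
Since degrees are at most $\log n$, this gives $\|\varphi\|_\infty\le(\log n)^C/\sqrt n$. It follows that $P_-w=\sqrt n\varphi-bP_-g$ has entries bounded by $(\log n)^C$, while $\|P_-w\|^2\le n^{1-1/25}\log n$. Hence $\|P_-w\|_4^4=o(n)$, and Lemma \ref{lln} gives $\|\varphi\|_4^4\le C/n$.

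The constants in Conditions 2 and 4 depend only on $d$, so we can choose $K=K(d)$.
\end{proof}

\subsection{The Perron Eigenvalue and the Susceptibility}
In this subsection we apply Proposition \ref{ER} with $\eta=1/200$. This makes Lemma \ref{selfint} and the bounds \eqref{rankone} and \eqref{Am} available, with parameters that depend only on $d$. In particular, \eqref{fisher} and \eqref{Am} give
\begin{equation}\label{sub}
\|\Sigma\|\le C\log^2n+\frac C{1-\theta\rho}\qquad\text{if }\theta\rho<1.
\end{equation}
Let $M=\sum_v\sigma_v$. By Theorem 1.2 of \cite{PS26}, at $\beta_c$ the law of $n^{-3/4}M$ given $G$ converges in distribution to a random probability measure that almost surely has a density. Since $\|\Sigma\|\ge\E_\mu M^2/n$, it follows that with high probability
\begin{equation}\label{PS}
\|\Sigma\|\ge\frac{\sqrt n}{\log\log n}\qquad\text{at }\beta=\beta_c.
\end{equation}
This input is needed only for the lower bounds on $\tmix$.

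\begin{lem}\label{rho}
With high probability, $|\rho/d-1|\le Cn^{-1/2}\log\log n$.
\end{lem}
\begin{proof}
Let $m=\lfloor\sqrt{n/(4K)}\rfloor$. By Lemma \ref{selfint}, the Perron walk of length $m$ is self-avoiding with probability at least $\frac12$. Each walk has probability at most $\rho^{1-m}(\log n)^{2K}/n$. By Markov's inequality, with high probability there are at most $nd^m\log n$ self-avoiding walks of length $m$. Hence $(\rho/d)^m\le2\rho(\log n)^{2K+1}$, which is the upper bound. If $\rho<d$, comparing \eqref{sub} and \eqref{PS} at $\theta=1/d$ gives the lower bound.
\end{proof}

For a set $\mathcal A$ of configurations, let
$$\tilde Z(\mathcal A)=2^{-n}\sum_{\sigma\in\mathcal A}\prod_{uv\in E}(1+\theta\sigma_u\sigma_v),\qquad\tilde Z=\tilde Z(\{-1,1\}^V).$$
At zero field, $\mu(\mathcal A)=\tilde Z(\mathcal A)/\tilde Z$. Expanding the product gives $\tilde Z\ge1$. The mean of the product over $G$ is $\prod_{u<v}(1+\frac{d\theta}n\sigma_u\sigma_v)\le e^{d\theta M^2/(2n)}$. At most $2^ne^{-n(y^2/2+y^4/12)}$ configurations have $M=yn$. Therefore
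\begin{equation}\label{annealed}
\E\,\tilde Z(M=yn)\le\exp\big(n(\eps y^2/2-y^4/12)\big).
\end{equation}

\begin{lem}\label{chi}
If $\eps\le n^{-a}$ for some fixed $a>0$, then with high probability $\|\Sigma\|\le C(n\eps_++\sqrt{n\log n})$.
\end{lem}
\begin{proof}
Let $y_0^2=12\eps_++10\sqrt{\log n/n}$. By \eqref{annealed}, $\E\,\mu(|M|\ge y_0n)\le(n+1)e^{-ny_0^4/24}\le2n^{-3}$. So with high probability
$$\langle\one,\Sigma\one\rangle=\E_\mu M^2\le n^2y_0^2+1.$$
It remains to show that $\|\Sigma\|\le C\langle\one,\Sigma\one\rangle/n$ whenever $\|\Sigma\|\ge2n^{1/4}$.

Let $R$ be as in Section 3, and put $\Gamma=2\theta^RA_R$. Couple the measures $\mu(\cdot\mid\sigma_v=\pm1)$ monotonically. The two spins at $w$ then differ with probability $\Sigma(w,v)$. If $u$ is at distance at least $R$ from $v$, Lemma \ref{boundary} gives the Simon-type inequality $\Sigma(u,v)\le(\Gamma\Sigma)(u,v)$. The remaining entries of $\Sigma$ form a symmetric matrix with row sums at most $n^{1/4}$.

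Let $x\ge0$ be a unit top eigenvector of $\Sigma$. We get $\|\Sigma\|\le n^{1/4}+\|\Sigma\|\langle x,\Gamma x\rangle$, so $\langle x,\Gamma x\rangle\ge\frac12$. Lemma \ref{rho} gives $(\theta\rho)^{R-1}\le1+o(1)$, and then \eqref{rankone} implies $\langle x,\varphi\rangle\ge\frac25$. By Condition 2, the entries of $\varphi$ larger than $5\sqrt{K/n}$ form a vector of norm at most $\frac15$. Hence $\langle x,\one\rangle\ge c\sqrt n$. Since $\Sigma$ is positive semidefinite, $\langle\one,\Sigma\one\rangle\ge\|\Sigma\|\langle x,\one\rangle^2\ge c^2n\|\Sigma\|$.
\end{proof}

\begin{lem}\label{bethe}
If $\sqrt{\log n/n}\le\eps\le n^{-a}$ for some fixed $a>0$, then with high probability $\tilde Z\ge e^{cn\eps^2}$.
\end{lem}
\begin{proof}
We use Ruozzi's theorem \cite{Ruozzi} that the Bethe approximation is a lower bound for the ferromagnetic partition function $Z=2^n(\cosh\beta)^{|E|}\tilde Z$. It states that for any laws $b_v$ of single spins and laws $b_{uv}$ of pairs with marginals $b_u,b_v$,
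$$\log Z\ge\sum_{uv\in E}\big(\beta\,\E_{b_{uv}}[\sigma_u\sigma_v]+\mathrm{Ent}(b_{uv})\big)-\sum_v(\deg v-1)\,\mathrm{Ent}(b_v),$$
where $\mathrm{Ent}$ is Shannon entropy.

Let $b_v$ have a small mean $m_v$, so that $\mathrm{Ent}(b_v)=\log2-m_v^2/2+O(m_v^4)$. Each edge term equals $\log(4\cosh\beta)$ minus the entropy of $b_{uv}$ relative to the Ising model on one edge. The minimum of this relative entropy is the Legendre transform of the logarithmic moment generating function of the two spins. It is even and smooth near the origin, so it equals
$$\frac{m_u^2+m_v^2-2\theta m_um_v}{2(1-\theta^2)}+O(m_u^4+m_v^4).$$
Let $\mathcal D$ be the diagonal matrix of degrees and $\mathcal H=(1-\theta^2)I+\theta^2\mathcal D-\theta A_1$. Summing, we obtain
\begin{equation}\label{bethe2}
\log\tilde Z\ge-\frac{\langle m,\mathcal Hm\rangle}{2(1-\theta^2)}-C\sum_v(1+\deg v)\,m_v^4.
\end{equation}
Summing \eqref{eig} against $\psi(\bar e)$, $\varphi(e_+)$ and $\varphi(e_-)$ gives, respectively,
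$$\|\varphi\|^2=\rho+\|\psi\|^2,\qquad\langle\varphi,\mathcal D\varphi\rangle=2\rho+(\rho^2+1)\|\psi\|^2,\qquad\langle\varphi,A_1\varphi\rangle=\rho^2+1+2\rho\|\psi\|^2.$$
By Lemma \ref{rho}, $\theta\rho-1\in[\eps/2,2\eps]$. Hence
$$\langle\varphi,\mathcal H\varphi\rangle=(1-\theta\rho)(\rho-\theta)+(1-\theta\rho)^2\|\psi\|^2\le-c\eps.$$
Also, by \eqref{eig}, $\sum_v\deg(v)\varphi(v)^4=\sum_e\varphi(e_+)^4\le C\|\psi\|_4^4\le C/n$. Take $m=s\sqrt{n\eps}\,\varphi$ with $s$ a small constant. Its entries tend to $0$ by Condition 2, and \eqref{bethe2} gives $\log\tilde Z\ge(cs^2-Cs^4)n\eps^2$.
\end{proof}

\section{Proof of Theorem \ref{window}}
We work on the high probability events of Section 4, and write $z=\sqrt n\,\eps_+$.

\subsection{Upper Bound}
Fix $\eta<\min(a/2,1/100)$, and apply Theorem \ref{determ} with the parameters given by Proposition \ref{ER}.

If $\eps\le-n^{-1/2}\log n$, then Lemma \ref{rho} gives $\theta\rho\le1-\eps_-/2$. By \eqref{sub} we may take $\xi=0$ and $\Lambda=T_\eps\log^3n$.

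Otherwise $T_\eps\ge\sqrt n/\log n$. By Lemmas \ref{rho} and \ref{chi} we may take
$$\xi=Cn^{-1/2}(z+\log\log n),\qquad\Lambda=C\sqrt n\,\big(z+\sqrt{\log n}\big).$$
Then $\Lambda\le n^\eta T_\eps e^{z^2}$. By the arithmetic-geometric mean inequality, $C'\xi\Lambda\le\eta\log n+C''z^2$ for large $n$, where $C''$ depends on $d$ and $\eta$.

In both cases, $\tmix\le n^{C\eta}T_\eps e^{(C''+1)z^2}$ for all external fields, where $C$ depends only on $d$. Since $\eta$ can be taken arbitrarily small, this proves the upper bound.

\subsection{Lower Bound}
Here the field is zero. Linear test functions in the definition of $\trel$ give $\trel\ge\|\Sigma\|$. The Lebowitz inequality \cite{Leb} states that $\Cov(\sigma_u\sigma_v,\sigma_x\sigma_y)\le\Sigma(u,x)\Sigma(y,v)+\Sigma(u,y)\Sigma(x,v)$. Summing over edges $xy$ gives
$$0\le\frac{\mathrm d}{\mathrm d\beta}\Sigma\le\Sigma A_1\Sigma$$
entrywise. So $1/\|\Sigma\|$ is nonincreasing in $\beta$, and is Lipschitz with constant $\|A_1\|\le\log n$. Since $\beta_c-\beta\le C\eps_-$, the bound \eqref{PS} yields
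\begin{equation}\label{low1}
\trel\ge T_\eps/\log^2n.
\end{equation}
If $z\le\sqrt{\log n}$, this proves the lower bound for any $c\le\eta/2$.

Suppose now that $z>\sqrt{\log n}$. By \eqref{annealed} and Markov's inequality, $\tilde Z(|M|\le2)\le n$ with high probability. Lemma \ref{bethe} then gives $\mu(|M|\le2)\le ne^{-c_1z^2}$ for some $c_1=c_1(d)>0$. The test function $\operatorname{sign}(M)$ has variance $1-\mu(M=0)$ and Dirichlet form at most $n\mu(|M|\le2)$. Together with $\trel\ge1$, this gives
\begin{equation}\label{low2}
\trel\ge n^{-3}e^{c_1z^2}.
\end{equation}
For $\eta<1$, take the geometric mean of \eqref{low1} and \eqref{low2} with weights $1-\eta/7$ and $\eta/7$. This gives $\tmix\ge\trel\log2\ge n^{1/2-\eta}e^{c_1\eta z^2/7}$ for large $n$. The proof of Theorem \ref{window}, and with it that of Theorem \ref{main}, is complete. \qed

\end{document}
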